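\documentclass[3p]{elsarticle}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{defi}{Definition}[section]
\newtheorem{remark}[defi]{Remark}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem{notation}[defi]{Notation}
\newtheorem{prop}[defi]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iso}{\cong}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Jac}{\operatorname{Jac}}
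\newcommand{\rank}{\operatorname{rank}}
\newcommand{\pr}{\operatorname{pr}}

\title{The modular and $p$-adic group rings of a compact $p$-adic Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{frontmatter}
\begin{abstract}
Let $G$ be a compact $p$-adic Lie group with semisimple Lie algebra and no non-trivial finite normal subgroup. We prove that $G$ can be recovered from the module category of $\Z_p[[G]]$. It can even be recovered from the module category of $\F_p[[G]]$, provided $G$ is pro-$p$ or its Lie algebra has no ideal of dimension three. In both cases every Morita equivalence with the completed group ring of a profinite group comes from a group isomorphism and a linear character. The passage from characteristic $p$ to characteristic zero rests on a unique lifting theorem for $\F_p[[G]]$. We also solve the modular isomorphism problem for a large class of analytic pro-$p$ groups which need not be semisimple.
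\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $k$ be a finite field of characteristic $p$ and let $\OO$ be its ring of Witt vectors. Eisele proved in \cite{Eis14} that, for $k\supseteq\F_{p^f}$, the order $\OO\SL_2(p^f)$ is the only lift of $k\SL_2(p^f)$ satisfying certain ring-theoretic conditions. Behind this lies the question of how much of a group $G$ is visible in its group algebra in characteristic $p$. The question has three parts. Does $kG$ determine $\OO G$? Does either ring determine $G$? Do equivalences between module categories come from the groups? We answer all three for compact semisimple $p$-adic Lie groups such as $\PGL_n(\Z_p)$ with $n\geq 3$ and $\PSL_2(\Z_p[\zeta_{p^f-1}])$ with $f\geq 2$. The role of the group ring is played by the completed group ring, or Iwasawa algebra.

Our main result is a rigidity theorem (see Theorem \ref{thm_main}). Let $G$ be a compact $p$-adic Lie group with semisimple Lie algebra $\fg$ and no non-trivial finite normal subgroup, and let $H$ be any profinite group. Then every Morita equivalence between $\OO[[G]]$ and $\OO[[H]]$ is given by an isomorphism $G\iso H$ and a linear character. The same holds over $k$ if $\fg$ has no ideal of dimension three or if $G$ is pro-$p$. So the category of smooth representations of $G$ in characteristic $p$ determines $G$, and it has only the obvious self-equivalences. When $\fg$ has no ideal of dimension three we also show that $\OO[[G]]$ is the only lift of $k[[G]]$ having a lattice of rank prime to $p$ (Theorem \ref{thm_lifting}). A second argument shows that $k[[G]]$ determines many analytic pro-$p$ groups which are not semisimple (Theorem \ref{thm_prop_iso}).

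The situation for finite groups is different. Roggenkamp and Scott \cite{RS87} and Weiss \cite{Wei88} proved that a finite $p$-group is determined by its $p$-adic group ring. Its modular group algebra does not suffice if $p=2$ \cite{GMR22}, so unique lifting fails in general. For odd $p$ the modular isomorphism problem is open; see \cite{Mar22} for a survey and \cite{Tuz26} for recent progress. Boltje, Kessar and Linckelmann \cite{BKL20} used Weiss's work to describe Morita self-equivalences of certain blocks, and Eisele and MacQuarrie \cite{EM26} studied profinite blocks with defect group $\Z_p^n$. For the groups considered here, the closest results known to us are the computations of centers by Ardakov \cite{Ard04} for completed group algebras and by Kohlhaase \cite{Koh07} for distribution algebras.

The method of \cite{Eis14} uses a derived equivalence with the Brauer correspondent, which requires abelian defect groups. We use instead that a conjugacy class of dimension $c$ contributes to Hochschild cohomology only in degrees $\geq c$. This yields unique lifting, and lets us lift a Morita equivalence to $\OO$. There, the center of the enveloping algebra of $\fg$ shows that the equivalence respects representations with finite image, and Weiss's theorem then produces a group isomorphism. For pro-$p$ groups we stay in characteristic $p$ and descend through a chain of subgroups of index $p$.

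\section{Notation and technical prerequisites}

We write $K$ for the field of fractions of $\OO$, and $R$ stands for either $k$ or $\OO$. A \emph{Lie group} is a compact analytic group over $\Q_p$. Subgroups of profinite groups are closed, and homomorphisms of profinite groups and of their group rings are continuous.

\begin{notation}
Let $G$ be a profinite group and let $F$ be a field of characteristic $p$.
\begin{itemize}
\item $R[[G]]$ and $F[[G]]$: the inverse limits of $R[G/N]$ and $F[G/N]$ over the open normal subgroups $N$. We view their elements as measures on $G$. For a closed subset $Y\subseteq G$, the space $F[[Y]]$ consists of the measures supported on $Y$.
\item $\eps$ and $I(G)$: the augmentation map and its kernel.
\item $H^i(G,-)$: continuous cochain cohomology. When $F[[G]]$ occurs as a coefficient module, $G$ acts on it by conjugation.
\item $\delta(g)$, for $g$ in a Lie group $G$: the dimension of the conjugacy class of $g$, that is,
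\begin{equation}
\delta(g)=\dim G-\dim C_G(g)=\rank(\Ad(g)-1).
\end{equation}
Thus $\delta(g)=0$ if and only if the class of $g$ is finite.
\end{itemize}
\end{notation}

\begin{defi}
Let $G$ and $H$ be profinite groups. A \emph{Morita bimodule} between $R[[G]]$ and $R[[H]]$ is an $R[[G]]$-$R[[H]]$-bimodule of the form $X=e\cdot R[[H]]^n$. Here $e$ is a full idempotent in $M_n(R[[H]])$, and $R[[G]]$ acts through an $R$-algebra isomorphism $R[[G]]\iso eM_n(R[[H]])e$.

We call $X$ \emph{standard} if there are an isomorphism $\beta:G\to H$ and a homomorphism $\lambda:G\to R^\times$ such that $X$ is isomorphic to $R[[H]]$, with $g\in G$ acting as left multiplication by $\lambda(g)\beta(g)$.
\end{defi}

\begin{remark}\label{rem_smooth}
A Morita bimodule is finitely generated and projective on either side. If $G$ is a Lie group, then $k[[G]]$ has finitely many simple modules. By duality and Morita theory for pseudocompact rings \cite[Chapter IV]{Gab62}, every $k$-linear equivalence between the categories of smooth $k$-representations of $G$ and of $H$ is then given by a Morita bimodule.
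\end{remark}

\begin{lemma}\label{lem_delta}
Let $G$ be a Lie group with semisimple Lie algebra $\fg$ and no non-trivial finite normal subgroup, and let $1\neq g\in G$. Then $\delta(g)\geq2$. If $\fg$ has no ideal of dimension three, then $\delta(g)\geq 3$.
\begin{proof}
The kernel of $\Ad$ is a normal subgroup of dimension zero, hence trivial. So it suffices to show the following: if $\gamma\neq1$ is an automorphism of $\fg$ with $\rank(\gamma-1)\leq2$, then this rank is two and $\fg$ has an ideal of dimension three. By Jordan decomposition we may assume that $\gamma$ is semisimple or unipotent.

If $\gamma$ is semisimple, then $\fg=\fg^\gamma\oplus W$ with $W=(\gamma-1)\fg$ and $[\fg^\gamma,W]\subseteq W$. Hence $W+[W,W]$ is a non-zero ideal. Non-zero ideals have dimension at least three, so $\dim W=2$ and this ideal has dimension three.

If $\gamma$ is unipotent, then $\gamma=\exp(\ad x)$ for a nilpotent element $x\neq0$. Embed $x$ in a subalgebra $\mathfrak s\iso\mathfrak{sl}_2$. Each irreducible $\mathfrak s$-summand of $\fg$ of dimension $m$ contributes $m-1$ to $\rank(\ad x)=\rank(\gamma-1)$, and $\mathfrak s$ itself contributes two. So all other summands are trivial, and $\mathfrak s$ is an ideal.
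\end{proof}
\end{lemma}

The next lemma uses the orbit counting argument of Coleman \cite{Col64}; compare also \cite{Ard04}.

\begin{lemma}\label{lem_coleman}
Let $H$ be a Lie group with $\delta(h)>0$ for all $h\neq1$. Let $M$ be a pro-$p$ group and let $\alpha,\alpha':M\to H$ be homomorphisms with $\alpha(M)$ open. If $y\in R[[H]]$ satisfies
\begin{equation}
\alpha'(m)\cdot y=y\cdot\alpha(m)\quad\textrm{for all } m\in M,
\end{equation}
then $y\in R\cdot h$ for some $h\in H$. In particular, the centralizer in $R[[H]]$ of an open subgroup of $H$ is $R$.
\begin{proof}
The measure $y$ is invariant under the action $x\mapsto\alpha'(m)x\alpha(m)^{-1}$ of $M$ on $H$. If $x$ and $x'$ both have finite orbits, then $x^{-1}x'$ centralizes an open subgroup of $H$, so $x=x'$.

Let $Z\subseteq H$ be a compact open set containing no point with finite orbit. It is stabilized by an open subgroup $M_0$ of $M$. Given $r$, compactness provides an open normal subgroup $V$ of $H$ such that $Z$ is a union of cosets of $V$ and every $M_0$-orbit on $Z/V$ has length at least $p^r$. These lengths are powers of $p$, so $y(Z)\in p^rR$. Hence $y(Z)=0$, and the support of $y$ has at most one point. For the last assertion take both $\alpha$ and $\alpha'$ to be the inclusion of an open pro-$p$ subgroup.
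\end{proof}
\end{lemma}

\section{Theorems of Lazard, Weiss, Schneider and Teitelbaum}

We now state the main results that we take from the literature, and deduce some first properties of Morita bimodules.

\begin{thm}[Lazard \cite{Laz65}, Serre \cite{Ser65}; see also \cite{DDMS}]\label{thm_lazard}
Let $G$ be a Lie group of dimension $d$ and let $F$ be a field of characteristic $p$.
\begin{enumerate}
\item $G$ has arbitrarily small open normal torsion-free pro-$p$ subgroups $U$ for which the $I(U)$-adic graded ring of $k[[U]]$ is a polynomial ring in $d$ variables. The ring $R[[G]]$ is noetherian, and the cohomology groups of finite-dimensional smooth $F$-representations of $G$ are finite-dimensional.
\item Assume $G$ is torsion-free and pro-$p$. Then $H^j(G,F)=0$ for $j>d$. For a finite-dimensional smooth $F$-representation $V$, the space $H^i(G,V)$ is naturally dual to $H^{d-i}(G,V^*)$.
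\item A finitely generated pro-$p$ group is a Lie group if two consecutive terms of its Jennings series coincide.
\end{enumerate}
\end{thm}

\begin{thm}[Weiss \cite{Wei88}; see \cite{MSZ20} for general $\OO$]\label{thm_weiss}
Let $P$ be a finite $p$-group, $Q$ a normal subgroup of $P$ and $L$ an $\OO P$-lattice. If $L$ is free over $\OO Q$ and $L^Q$ is a permutation lattice for $P/Q$, then $L$ is a permutation lattice for $P$.
\end{thm}

\begin{thm}[Schneider and Teitelbaum \cite{ST02}, {\cite[\S\S4--5]{ST03}}]\label{thm_st}
Let $H$ be a Lie group, and let $D(H)$ be the continuous dual of the space of locally analytic functions $H\to K$. Under convolution $D(H)$ is a Fr\'echet algebra which is the inverse limit of a sequence of Banach algebras. Integration defines a continuous ring homomorphism $\OO[[H]]\to D(H)$.
\end{thm}

For an open normal subgroup $N$ of $H$, restriction to functions on $H/N$ is a continuous algebra homomorphism $D(H)\to K[H/N]$. We will also use that a continuous homomorphism from a Lie group to the unit group of a $\Q_p$-Banach algebra is analytic \cite[III, \S8.1]{Bou}.

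\begin{lemma}\label{lem_H}
Let $G$ be a Lie group with $\delta(g)>0$ for all $g\neq1$. Let $H$ be a profinite group and let $X$ be a Morita bimodule between $k[[G]]$ and $k[[H]]$.
\begin{enumerate}
\item $H$ is a Lie group, and $\delta(h)>0$ for all $1\neq h\in H$.
\item Let $L$ range over the $\OO H$-lattices on which $H$ acts through a finite quotient. Then the numbers $\dim_k(X\otimes_{k[[H]]}L/pL)$ have greatest common divisor one.
\end{enumerate}
\begin{proof}
Put $J=\Jac(k[[H]])$. By Theorem \ref{thm_lazard}(1), the codimensions of the powers of $\Jac(k[[G]])$ grow polynomially. By Morita invariance the same holds for the powers of $J$, and $k[[H]]$ is noetherian. In particular the $J^n$ are open, and $P=H\cap(1+J)$ is an open normal pro-$p$ subgroup of $H$. Some power of $J$ lies in $I(P)k[[H]]$. Therefore $P$ is finitely generated and $\dim_k k[[P]]/I(P)^n$ grows polynomially.

Suppose that all quotients of the Jennings series of $P$ were non-trivial. By Jennings' theorem, $\dim_k I(P)^n/I(P)^{n+1}$ would then be at least the number of partitions of $n$ into distinct parts, which is not polynomially bounded. So $H$ is a Lie group by Theorem \ref{thm_lazard}(3). The center of $k[[H]]$ is isomorphic to that of $k[[G]]$, which is $k$ by Lemma \ref{lem_coleman}. Hence $H$ has no finite conjugacy class other than $\{1\}$.

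For the second part, write the trivial $k[[G]]$-module as $X\otimes_{k[[H]]}S$ with $S$ simple. The group $P$ acts trivially on $S$. The decomposition map of $H/P$ is surjective \cite[Theorem 33]{Ser77}, so the class of $S$ in the Grothendieck group is an integral combination of classes $[L/pL]$. Now apply the exact functor $X\otimes_{k[[H]]}-$ and take dimensions.
\end{proof}
\end{lemma}

\section{The algebra $k[[G]]$ and its lifts}

\begin{prop}\label{prop_cohomology}
Let $G$ be a Lie group and let $F$ be a field of characteristic $p$. Let $Y\subseteq G$ be a closed subset which is stable under conjugation, and assume $\delta(g)>n$ for all $g\notin Y$. Then
\begin{equation}
H^i\big(G,\,F[[G]]/F[[Y]]\big)=0\quad\textrm{for } 0\leq i\leq n.
\end{equation}
\begin{proof}
The coefficient module is the inverse limit of a sequence of finite-dimensional smooth representations. Their cohomology groups are finite-dimensional, so cohomology, long exact sequences and the Hochschild--Serre spectral sequence all pass to the limit. It therefore suffices to prove the vanishing for an open normal torsion-free pro-$p$ subgroup $U$ of $G$, with the same coefficients.

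Write $C(Z)$ for the space of locally constant $F$-valued functions on a closed subset $Z$ of $G$. The continuous dual of $F[[G]]/F[[Y]]$ is the union of the spaces $C(Z)$, where $Z$ ranges over the $U$-stable compact open subsets of $G\setminus Y$. Put $d=\dim G$. By Poincar\'e duality we need to show that $H^j(U,C(Z))=0$ for $j\geq d-n$.

Let $z\in Z$ and let $z^U$ be its $U$-orbit. Shapiro's lemma and Theorem \ref{thm_lazard}(2) give
\begin{equation}
H^j(U,C(z^U))\iso H^j(C_U(z),F)=0,
\end{equation}
because $\dim C_U(z)=d-\delta(z)<j$. Now $C(z^U)$ is the direct limit of the $C(Z')$, where $Z'$ ranges over the $U$-stable compact open neighborhoods of $z^U$ in $Z$. So a given class in $H^j(U,C(Z))$ restricts to zero on one such neighborhood of each orbit. By compactness, $Z$ is a finite disjoint union of $U$-stable compact open sets on which the class vanishes. Hence the class is zero.
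\end{proof}
\end{prop}

\begin{defi}
A \emph{lift} of $k[[G]]$ is a profinite $\OO$-algebra $\Lambda$ without $p$-torsion, together with an isomorphism of topological $k$-algebras $\Lambda/p\Lambda\iso k[[G]]$. A \emph{$\Lambda$-lattice} is a continuous $\Lambda$-module which is free of finite rank over $\OO$.
\end{defi}

\begin{thm}[Unique lifting]\label{thm_lifting}
Let $G$ be a Lie group with $\delta(g)\geq3$ for all $g\neq1$. Let $\Lambda$ be a lift of $k[[G]]$ which has a lattice of rank prime to $p$. Then there is an isomorphism $\OO[[G]]\to\Lambda$ inducing the identity on $k[[G]]$.
\begin{proof}
Let $\Gamma_n$ be the quotient of $(\Lambda/p^n\Lambda)^\times$ by the image of $1+p\OO$. Then $\Gamma_1=k[[G]]^\times$. Sending $1+p^nx$ to the class of $x$ identifies the kernel of $\Gamma_{n+1}\to\Gamma_n$ with $k[[G]]/k$. This gives an exact sequence of profinite groups
\begin{equation}
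1\longrightarrow k[[G]]/k\longrightarrow\Gamma_{n+1}\longrightarrow\Gamma_n\longrightarrow1,
\end{equation}
in which $\Gamma_n$ acts on the kernel by conjugation through $\Gamma_1$. Suppose the inclusion $G\to\Gamma_1$ has been lifted to $\Gamma_n$. The obstruction to lifting it to $\Gamma_{n+1}$ lies in $H^2(G,k[[G]]/k)$, which is zero by Proposition \ref{prop_cohomology} with $Y=\{1\}$. In the limit we get a homomorphism $G\to\Lambda^\times/(1+p\OO)$. The preimage $\tilde G\leq\Lambda^\times$ of its image is a central extension of $G$ by $1+p\OO$.

Let $L$ be a lattice of rank $m$ prime to $p$. Compose the determinant $\tilde G\to\OO^\times$ of $L$ with the projection of $\OO^\times\iso k^\times\times(1+p\OO)$ onto its second factor. On $1+p\OO$ this homomorphism is the $m$-th power map, which is bijective. So its kernel maps isomorphically onto $G$.

We obtain a homomorphism $G\to\Lambda^\times$, and hence a homomorphism $\OO[[G]]\to\Lambda$ which is the identity modulo $p$. Both rings are $p$-adically complete and have no $p$-torsion, so it is an isomorphism.
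\end{proof}
\end{thm}

\begin{corollary}\label{cor_lift_morita}
Let $G$ be as in Theorem \ref{thm_lifting} and let $H$ be a profinite group. Every Morita bimodule between $k[[G]]$ and $k[[H]]$ is the reduction of a Morita bimodule between $\OO[[G]]$ and $\OO[[H]]$.
\begin{proof}
Let $X=e\cdot k[[H]]^n$, and lift $e$ to an idempotent $\hat e\in M_n(\OO[[H]])$. Then $\hat e$ is full, and $\Lambda=\hat eM_n(\OO[[H]])\hat e$ is a lift of $k[[G]]$. By Lemma \ref{lem_H}(2), one of the $\Lambda$-lattices $\hat e\cdot L^n$ has rank prime to $p$. So Theorem \ref{thm_lifting} applies.
\end{proof}
\end{corollary}

\section{Morita equivalences over $\OO$}

In this section $G$ is a Lie group with semisimple Lie algebra $\fg$ and no non-trivial finite normal subgroup. We fix a profinite group $H$ and a Morita bimodule $X=e\cdot\OO[[H]]^n$ between $\OO[[G]]$ and $\OO[[H]]$. By Lemma \ref{lem_delta} we may apply Lemma \ref{lem_H} to $X/pX$. Thus $H$ is a Lie group with $\delta(h)>0$ for all $h\neq1$.

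Weiss's theorem concerns finite groups, and a Morita equivalence does not obviously preserve representations with finite image. Our first task is to show that it does. The following lemma is a simple variant of Kohlhaase's theorem on the support of invariant distributions \cite{Koh07}.

\begin{lemma}\label{lem_distribution}
Let $z\in D(H)$ commute with $H$. For every open normal subgroup $N$ of $H$, the image of $z$ in $K[H/N]$ is the scalar $z(1_H)$. Here $1_Z$ denotes the characteristic function of a set $Z$.
\begin{proof}
For $x$ in the Lie algebra of $H$, let $\xi_x$ be the vector field on $H$ generating conjugation by $\exp(tx)$. The distribution $z$ is invariant under conjugation. Differentiating shows that $z(\xi_x\phi)=0$ for every locally analytic function $\phi$.

Let $h\neq1$. Since $\Ad(h)\neq1$, there is an $x$ for which $\xi_x$ does not vanish at $h$. Choose a hypersurface through $h$ transversal to $\xi_x$. By the inverse function theorem, the map $(t,s)\mapsto\exp(tx)\,s\,\exp(-tx)$, with $s$ in this hypersurface, parametrizes a compact open neighborhood $W$ of $h$. The coordinate $t$ is a locally analytic function on $W$ with $\xi_xt=1$. For any compact open subset $Z\subseteq W$ we get
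\begin{equation}
z(1_Z)=z\big(\xi_x(1_Z\cdot t)\big)=0.
\end{equation}
A coset $hN\neq N$ is a finite disjoint union of such sets $Z$. Hence $z(1_{hN})=0$, and so $z(1_N)=z(1_H)$.
\end{proof}
\end{lemma}

\begin{prop}\label{prop_finite_image}
Let $L$ be an $\OO H$-lattice on which $H$ acts through a finite quotient. Then $G$ acts on $X\otimes_{\OO[[H]]}L$ through a finite quotient.
\begin{proof}
Consider the continuous homomorphism
\begin{equation}
\OO[[G]]\iso eM_n(\OO[[H]])e\longrightarrow eM_n(D(H))e.
\end{equation}
Its target is an inverse limit of Banach algebras, and the homomorphism from $G$ to the unit group of each of them is analytic. The differentials are compatible. They extend to an algebra homomorphism $U(\fg)\to eM_n(D(H))e$, which is equivariant for the adjoint action of $G$ on the source and conjugation on the target.

Let $c\in U(\fg)^G$. Its image commutes with $G$, and hence with $eM_n(\OO[[H]])e$. The center of a bimodule is a Morita invariant, so this image is $z\cdot e$ for some $z\in D(H)$ commuting with $\OO[[H]]$. By Lemma \ref{lem_distribution}, the element $c$ acts on the $\fg$-module
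\begin{equation}
V_L:=\bar K\otimes_\OO X\otimes_{\OO[[H]]}L
\end{equation}
as the scalar $z(1_H)$. This scalar does not depend on $L$.

The ring $U(\fg)^G$ is the ring of $G$-invariants in the center of $U(\fg)$, and $G$ acts on this center through a finite quotient. So the infinitesimal characters of the irreducible $\fg$-constituents of all the $V_L$ lie in a single $G$-orbit. A finite-dimensional irreducible module is determined by its infinitesimal character. Hence these constituents are twists of one another by automorphisms of $\fg$, and they all have the same dimension.

This common dimension divides $\dim V_L$ for all $L$, so it is one by Lemma \ref{lem_H}(2). As $\fg$ is semisimple, it acts trivially on $V_L$. Thus an open subgroup of $G$ acts trivially as well.
\end{proof}
\end{prop}

\begin{lemma}\label{lem_basis}
Let $N$ be an open normal pro-$p$ subgroup of $H$. There are an open normal pro-$p$ subgroup $M$ of $G$, a basis $w_1,\ldots,w_r$ of $X$ as a right $\OO[[N]]$-module, and homomorphisms $\alpha_i:M\to N$ such that
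\begin{equation}\label{eqn_basis}
m\cdot w_i=w_i\cdot\alpha_i(m)\quad\textrm{for all } m\in M \textrm{ and all } i.
\end{equation}
\begin{proof}
The module $X$ is finitely generated and projective over the local ring $\OO[[N]]$, hence free of some rank $r$. For an open normal subgroup $N'$ of $H$ contained in $N$, put $X_{N'}=X\otimes_{\OO[[H]]}\OO[H/N']$. By Proposition \ref{prop_finite_image} we can choose $M$ acting trivially on $X_N$. The same proposition shows that the image $\bar M$ of $M$ in the automorphism group of $X_{N'}$ is finite.

Thus $X_{N'}$ is a lattice for the finite $p$-group $\bar M\times N/N'$, and it is free over $\OO[N/N']$. The norm map identifies $X_N$ with its lattice of $N$-fixed points, so $M$ acts trivially on the latter. By Theorem \ref{thm_weiss}, $X_{N'}$ has an $\OO$-basis permuted by $\bar M\times N/N'$. The group $N/N'$ permutes this basis freely, because the lattice is free. The group $M$ fixes the sum over each $N$-orbit, and therefore stabilizes each $N$-orbit.

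Choosing orbit representatives gives an $\OO[N/N']$-basis $(w_1,\ldots,w_r)$ of $X_{N'}$ with $Mw_i\subseteq w_iN$ for all $i$. The bases with this property form a non-empty compact subset of $(X_{N'})^r$, and these subsets form an inverse system as $N'$ varies. An element of the inverse limit is an $\OO[[N]]$-basis of $X$ with $Mw_i\subseteq w_iN$. Equation (\ref{eqn_basis}) now defines the homomorphisms $\alpha_i$.
\end{proof}
\end{lemma}

It remains to pass from open subgroups to the whole groups. The argument is in the spirit of the computation of bimodules over von Neumann algebras, as in \cite{Vae08}.

\begin{thm}\label{thm_integral}
The bimodule $X$ is standard.
\begin{proof}
Use Lemma \ref{lem_basis} and put $w=w_1$ and $\alpha=\alpha_1$. As $X$ is finitely generated over $\OO[[M]]$, so is its direct summand $w\OO[[N]]$. Hence $\OO[[N]]$ is finitely generated over $\OO[[\alpha(M)]]$, which means that $\alpha(M)$ is open in $H$.

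Let $\pr:\OO[[H]]\to\OO[[N]]$ be restriction of measures. Composition with $\pr$ is a bijection
\begin{equation}\label{eqn_reciprocity}
\Hom_{\OO[[H]]}(X,\OO[[H]])\longrightarrow\Hom_{\OO[[N]]}(X,\OO[[N]]).
\end{equation}
Let $f:X\to\OO[[H]]$ be the homomorphism for which $\pr(f(x))$ is the coefficient of $w$ in $x$. By (\ref{eqn_basis}) and the injectivity of (\ref{eqn_reciprocity}), we have $f(mx)=\alpha(m)f(x)$ for all $m\in M$. So $f(w)$ commutes with $\alpha(M)$, and it is a scalar by Lemma \ref{lem_coleman}. Since $\pr(f(w))=1$, we get $f(w)=1$.

Therefore $x\mapsto w\cdot f(x)$ is a non-zero idempotent in $\End_{\OO[[H]]}(X)=\OO[[G]]$. It commutes with $M$, so it equals $1$ by Lemma \ref{lem_coleman} applied to $G$. This shows that $X$ is a free right $\OO[[H]]$-module with basis $w$. The rule $a\cdot w=w\cdot\varphi(a)$ defines an isomorphism $\varphi:\OO[[G]]\to\OO[[H]]$ which restricts to $\alpha$ on $M$.

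For $g\in G$ and $m\in M$ we have
\begin{equation}
\alpha(gmg^{-1})\cdot\varphi(g)=\varphi(g)\cdot\alpha(m).
\end{equation}
Lemma \ref{lem_coleman} gives $\varphi(g)=\lambda(g)\beta(g)$ with $\lambda(g)\in\OO^\times$ and $\beta(g)\in H$. Both $\lambda$ and $\beta$ are continuous homomorphisms, and $\beta$ is bijective because $\varphi$ is.
\end{proof}
\end{thm}

\section{Pro-$p$ groups}

The lifting argument needs all non-trivial classes to have dimension at least three. For pro-$p$ groups we can do with less, by using the correspondence between gradings and diagonalizable derivations (see for instance \cite{FGM00}).

In this section $F=\bar k$ and $G$ is a pro-$p$ Lie group with arbitrary Lie algebra. We let $A$ be the closed subgroup generated by all $g\in G$ with $\delta(g)\leq1$; it is normal in $G$.

\begin{defi}
A \emph{group basis} of $F[[G]]$ is a pro-$p$ subgroup $H$ of $1+I(G)$ for which $F[[H]]\to F[[G]]$ is an isomorphism. For a normal subgroup $N$ of $G$, we call $H$ \emph{$N$-homogeneous} if each of its elements lies in $F[[N]]g$ for some $g\in G$.

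For a pro-$p$ group $N$ and a homomorphism $\chi:N\to(F,+)$, let $D_\chi$ be the continuous derivation of $F[[N]]$ given by $D_\chi(n)=\chi(n)n$ for $n\in N$.
\end{defi}

\begin{lemma}\label{lem_step}
Let $N_1\leq N$ be open normal subgroups of $G$ containing $A$, with $|N:N_1|=p$. Let $H$ be an $N$-homogeneous group basis. Then $u^{-1}Hu$ is $N_1$-homogeneous for some unit $u\in F[[N]]$.
\begin{proof}
Put $S=F[[N]]$, $J=\Jac(S)$ and $M=H\cap S$. Then $M$ is the kernel of a homomorphism $H\to G/N$, and comparing homogeneous components shows $S=F[[M]]$. Choose $\chi:N\to\F_p$ with kernel $N_1$, and put $D=D_\chi$. Note that $\chi$ is $G$-invariant and that $D^p=D$.

Proposition \ref{prop_cohomology}, applied to $N$ with $Y=A$ and $n=1$, has two consequences. First, $Z(S)\subseteq F[[A]]$, so $D$ vanishes on $Z(S)$. Second, every continuous derivation of $S$ differs by an inner derivation from one which sends each $n\in N$ into $F[[A]]n$. Derivations of the latter kind commute with $D$. So the commutator of $D$ with any continuous derivation is inner.

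\emph{Step 1: $D-D_\psi$ is inner for some $\psi\in\Hom(M,\F_p)$.}
The operators $[D_\eta,-]$, for $\eta$ in the finite group $\Hom(M,\F_p)$, commute with each other and satisfy $T^p=T$. So the space of continuous derivations is the sum of their joint eigenspaces, and so is the subspace of inner derivations. Since each $[D_\eta,D]$ is inner, $D$ differs by an inner derivation from a derivation $D_0$ commuting with all $D_\eta$.

Let $\psi:M\to F$ be the homomorphism $\eps\circ D_0|_M$, and put $E=D_0-D_\psi$. Then $\eps E=0$, and $E$ commutes with all $D_\eta$. It follows that $\eps D_\eta E=\eps ED_\eta=0$. The functionals $\eps D_\eta$ span the dual of $J/J^2$, so $E(S)\subseteq J^2$. Thus $E(J^i)\subseteq J^{i+1}$ for all $i$.

The inner derivations form an ideal closed under $p$-th powers. Therefore
\begin{equation}
D_0-D_0^p=D_{\psi-\psi^p}+E-E^p
\end{equation}
is inner. Composing with $\eps$, which annihilates the values of inner derivations, gives $\psi^p=\psi$. So $\psi$ takes values in $\F_p$, and $E-E^p=\ad(b)$ for some $b$, which we may take in $J$. Then $E=\sum_{i\geq0}(E-E^p)^{p^i}=\ad\big(\sum_{i\geq0}b^{p^i}\big)$ is inner, as required.

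\emph{Step 2: $D_\psi$ is conjugate to $D$ by a unit of $S$.}
Write $D_\psi=D+\ad(a)$ and define $\nabla(x)=D(x)+ax$. Then
\begin{equation}\label{eqn_nabla}
\nabla(xy)=\nabla(x)y+xD(y)=D_\psi(x)y+x\nabla(y).
\end{equation}
Since $D^p=D$ and $D_\psi^p=D_\psi$, the operator $\nabla^p$ satisfies the same identities. So $\nabla^p-\nabla$ is multiplication by some $z\in Z(S)$. Write $z=z_0+z_1$ with $z_0\in F$ and $z_1\in J$, and choose $c_0\in F$ with $c_0^p-c_0=z_0$. The central element $c=c_0-\sum_{i\geq 0} z_1^{p^i}$ satisfies $c^p-c=z$ and $D(c)=0$. After replacing $a$ by $a-c$ we have $\nabla^p=\nabla$.

Now $1$ is a sum of eigenvectors of $\nabla$. As $S$ is local, one of them is a unit $u$. Applying (\ref{eqn_nabla}) to $xu=u\cdot u^{-1}xu$ gives $D(u^{-1}xu)=u^{-1}D_\psi(x)u$. We replace $H$ by $u^{-1}Hu$, and may then assume $D_\psi=D$.

\emph{Step 3: $H$ is now $N_1$-homogeneous.}
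Write $h\in H$ as $h=sg$ with $s\in S^\times$ and $g\in G$. Conjugation by $g$ commutes with $D$, so conjugation by $h$ changes $D$ by an inner derivation. It also carries $D_\psi$ to $D_{\psi'}$ for some $\psi'\in\Hom(M,\F_p)$. Composing with $\eps$ shows $\psi'=\psi$.

Hence conjugation by $s$ commutes with $D$, which says that $t=s^{-1}D(s)$ is central. From $D(t)=0$ and $D^p=D$ we get $t^p=t$. As $Z(S)$ is local, $t\in\F_p$. So $s$ is an eigenvector of $D$, and thus $s\in F[[N_1]]n$ for some $n\in N$.
\end{proof}
\end{lemma}

\begin{prop}\label{prop_homogeneous}
Every group basis $H$ of $F[[G]]$ is conjugate under $F[[G]]^\times$ to an $A$-homogeneous one. If $H$ is $A$-homogeneous and $A'=H\cap F[[A]]$, then $H/A'\iso G/A$ and $F[[A']]=F[[A]]$.
\begin{proof}
Choose a finite or infinite chain $G=N_0>N_1>\cdots$ of open normal subgroups with successive indices $p$ and intersection $A$. Lemma \ref{lem_step} yields, one after the other, units $u_i\in F[[N_i]]$ such that the conjugate of $H$ by $u_0\cdots u_i$ is $N_{i+1}$-homogeneous.

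At each stage we are free to multiply $u_i$ on the right by a unit of $F[[A]]$. For an open normal subgroup $U$ of $G$ and all large $i$ we have $N_i\subseteq AU$, and then $F[[N_i]]$ and $F[[A]]$ have the same image in $F[G/U]$. So if the chain is infinite we can arrange $u_i\to1$. The product $u=u_0u_1\cdots$ then converges, and $u^{-1}Hu$ is $N_i$-homogeneous for all $i$. By compactness of $G$ it is $A$-homogeneous.

The remaining assertions hold with $N_i$ in place of $A$, by comparison of homogeneous components. They follow for $A$ by passing to the limit.
\end{proof}
\end{prop}

To deal with abelian $A$ we need a substitute in characteristic $p$ for the retraction from the normalized units of $\Z A$ onto $A$, on which Whitcomb's theorem \cite{Whi68} rests. We use the constant term of the logarithmic derivative. Let $W$ be the ring of Witt vectors of $F$.

\begin{lemma}\label{lem_residue}
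Let $q=p^n$ and $B\iso(\Z/q\Z)^r$, and let $V$ be the group of units of augmentation one in $FB$. There is an $\Aut(B)$-equivariant homomorphism $\rho:V\to W\otimes_\Z B$ such that $\rho(b)=1\otimes b$ for $b\in B$, and
\begin{equation}\label{eqn_linear_part}
\rho\Big(\sum_b v_bb\Big)\equiv\sum_b v_b^q\otimes b\pmod p.
\end{equation}
\begin{proof}
Let $d:WB\to WB\otimes_\Z B$ be the $W$-linear derivation with $d(b)=b\otimes b$. Let $\tau:WB\otimes_\Z B\to W\otimes_\Z B$ extract the coefficient of the identity element in the first factor. Then $\tau\circ d=0$. For $v\in V$ choose a lift $\hat v\in WB$ and put $\rho(v)=\tau(\hat v^{-1}d\hat v)$.

The logarithmic derivative turns products into sums, and
\begin{equation}
(1+py)^{-1}d(1+py)=\sum_{m\geq1}(-1)^{m-1}\frac{p^m}{m}\,d(y^m)
\end{equation}
is annihilated by $\tau$. Here $p^m/m\in\Z_p$, and the sum is finite. So $\rho$ is a well-defined homomorphism. It is clearly equivariant, and $\rho(b)=1\otimes b$.

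To prove (\ref{eqn_linear_part}) we compute modulo $p$, where $v^{-1}=v^{q-1}$. Expand $v^{q-1}dv$ as a sum over $q$-tuples $(b_1,\ldots,b_q)$ in $B$, and collect the tuples into orbits under cyclic rotation. An orbit of length $m$ contributes
\begin{equation}
v_{b_1}\cdots v_{b_q}\cdot s^{q/m}\otimes s,\quad\textrm{where } s=b_1\cdots b_m.
\end{equation}
This survives $\tau$ only if $s^{q/m}=1$. For $m>1$ that forces $s\in B^p$, and then the term vanishes modulo $p$. The orbits of length one give the right hand side of (\ref{eqn_linear_part}).
\end{proof}
\end{lemma}

\begin{thm}\label{thm_prop_iso}
Let $G$ be a pro-$p$ Lie group with no non-trivial finite normal subgroup. Let $H$ be a profinite group and let $X$ be a Morita bimodule between $k[[G]]$ and $k[[H]]$.
\begin{enumerate}
\item If $\delta(g)\geq2$ for all $g\neq1$, then $X$ is standard.
\item If the elements $g\in G$ with $\delta(g)\leq1$ commute with one another, then $G\iso H$.
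\end{enumerate}
\begin{proof}
Since $k[[G]]$ is local, $X$ is free of some rank $m$ as a left module, and $k[[H]]\iso M_m(k[[G]])$. The trivial module of $H$ forces $m=1$. So we may identify $X=k[[G]]=k[[H]]$, and $H$ becomes a group basis of $F[[G]]$.

In the first case $A=1$. Proposition \ref{prop_homogeneous} gives an isomorphism $\beta:G\to H$ and a unit $u\in F[[G]]$ with $\beta(g)u=ug$ for all $g\in G$. We may assume $\eps(u)=1$. Apply a $k$-linear retraction $F\to k$ to the coefficients of $u$. The result is a solution of the same equations in $k[[G]]$. It has augmentation one, so it is a unit, and $X$ is standard.

In the second case $A$ is abelian. Its torsion subgroup is finite and normal in $G$, so $A\iso\Z_p^r$ for some $r$. By Proposition \ref{prop_homogeneous} we may assume that $H$ is $A$-homogeneous. Then $G$ and $H$ are extensions of $Q=G/A$ by $A$ and by $A'$, respectively. As $F[[A']]=F[[A]]$ is a power series ring in $r$ variables, $A'\iso\Z_p^r$ as well.

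Fix $q=p^n$ with $n\geq 1$, and put $B=A/A^q$ and $B'=A'/A'^q$. Both $I(A^q)$ and $I(A'^q)$ generate the same ideal of $F[[A]]$ as the $q$-th powers of all elements of the radical. So we may identify $FB'=FB$, compatibly with the action of $Q$. Let $c\in H^2(Q,B)$ and $c'\in H^2(Q,B')$ be the classes of the extensions $G/A^q$ and $H/A'^q$. Since $H$ is $A$-homogeneous, $c$ and $c'$ have the same image in $H^2(Q,V)$, with $V$ as in Lemma \ref{lem_residue}. The restriction of $\rho$ to $B'$ therefore extends to a $W$-linear and $Q$-equivariant map
\begin{equation}
f:W\otimes B'\longrightarrow W\otimes B\quad\textrm{with}\quad f_*(1\otimes c')=1\otimes c.
\end{equation}
Both $F\otimes B'$ and $F\otimes B$ are identified with $\Jac(FB)/\Jac^2(FB)$. By (\ref{eqn_linear_part}), the matrix of $f$ modulo $p$ arises from the matrix of this identification by raising all entries to the $q$-th power. So $f$ is bijective.

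It remains to descend from $W$. The entries of $f$ come from a finite unramified extension of $\Z_p$, so the Krull--Schmidt theorem gives $B'\iso B$ as $Q$-modules. We identify the two and put $\mathcal E=\End_Q(B)$. Then $f$ is a unit of $W\otimes\mathcal E$, and $H^2(Q,W\otimes B)=W\otimes H^2(Q,B)$.

Apply an additive retraction $W/qW\to\Z/q\Z$ to $f$ and to $f^{-1}$. This gives $a,b\in\mathcal E$ with $ac'=c$ and $bc=c'$. If $\mathfrak a$ is the annihilator of $c'$ in $\mathcal E$, then $\mathcal Ea+\mathfrak a=\mathcal E$. The ring $\mathcal E$ is finite, so $a+\mathfrak a$ contains a unit \cite[Lemma 6.4]{Bas64}. This unit maps $c'$ to $c$. Hence $G/A^q\iso H/A'^q$.

As $q$ was arbitrary, the finitely generated profinite groups $G$ and $H$ have the same finite quotients. They are therefore isomorphic \cite[\S3.2]{RZ}.
\end{proof}
\end{thm}

\begin{remark}
The second part applies to every torsion-free open pro-$p$ subgroup of a connected reductive group over a finite extension of $\Q_p$, since there $\delta(g)\leq1$ forces $g$ to be central. It also applies to the group of upper unitriangular $n\times n$-matrices over $\Z_p$ for $n\geq4$. In that group a non-zero $(i,j)$-entry of $\log g$ gives $\delta(g)\geq(i-1)+(n-j)$, so only the positions $(1,n-1)$, $(1,n)$ and $(2,n)$ can occur when $\delta(g)\leq1$.
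\end{remark}

\section{Rigidity of $k[[G]]$}

We can now put the results of the last three sections together.

\begin{thm}[Rigidity]\label{thm_main}
Let $G$ be a compact $p$-adic Lie group with semisimple Lie algebra $\fg$ and no non-trivial finite normal subgroup. Assume that one of the following holds:
\begin{enumerate}
\item $R=\OO$.
\item $R=k$ and $\fg$ has no ideal of dimension three.
\item $R=k$ and $G$ is a pro-$p$ group.
\end{enumerate}
Then for any profinite group $H$, every Morita bimodule between $R[[G]]$ and $R[[H]]$ is standard. In particular, if $R[[G]]$ and $R[[H]]$ are Morita equivalent, then $G\iso H$.
\begin{proof}
The first case is Theorem \ref{thm_integral}. In the second case the bimodule lifts to $\OO$ by Lemma \ref{lem_delta} and Corollary \ref{cor_lift_morita}. The lift is standard by the first case, and hence so is its reduction. The third case follows from Lemma \ref{lem_delta} and Theorem \ref{thm_prop_iso}(1).
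\end{proof}
\end{thm}

\begin{corollary}
Let $G$ and $R$ be as in Theorem \ref{thm_main}. Every augmentation-preserving isomorphism $R[[G]]\to R[[H]]$ is the composite of a group isomorphism and an inner automorphism. The group of isomorphism classes of Morita bimodules from $R[[G]]$ to itself is
\begin{equation}
\Hom(G,R^\times)\rtimes\Out(G).
\end{equation}
\begin{proof}
An isomorphism defines a Morita bimodule. By the theorem it therefore has the form $g\mapsto\lambda(g)\beta(g)$ up to an inner automorphism, and $\lambda=1$ if it preserves augmentation.

For the second assertion, suppose that the automorphism $g\mapsto\lambda(g)\beta(g)$ of $R[[G]]$ is conjugation by a unit $y$. Since $\fg$ is perfect, $\lambda$ is trivial on an open pro-$p$ subgroup. Lemma \ref{lem_coleman} gives $y\in R^\times G$. So $\beta$ is inner and $\lambda=1$.
\end{proof}
\end{corollary}

\begin{corollary}
Let $E$ be a finite extension of $\Q_p$, let $\mathbf G$ be an adjoint semisimple group over $E$, and let $G$ be a compact open subgroup of $\mathbf G(E)$. If $E=\Q_p$, assume that $\mathbf G$ has no simple factor of dimension three. Then $\OO[[G]]$ is the only lift of $k[[G]]$ with a lattice of rank prime to $p$. Moreover, the $k$-linear category of smooth $k$-representations of $G$ determines $G$ among all profinite groups.
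\begin{proof}
A finite normal subgroup of $G$ lies in the kernel of $\Ad$, which is trivial. The Lie algebra of $G$ over $\Q_p$ is semisimple and has no ideal of dimension three. Now use Lemma \ref{lem_delta}, Theorems \ref{thm_lifting} and \ref{thm_main}, and Remark \ref{rem_smooth}.
\end{proof}
\end{corollary}

There is also a consequence for finite groups such as $\PGL_n(\Z/p^m\Z)$ with $n\geq3$.

\begin{corollary}
Let $G$ be as in case (2) or (3) of Theorem \ref{thm_main}, and let $N$ be an open normal subgroup of $G$. For all sufficiently small open normal subgroups $N'$ of $G$, every finite group $H$ with $kH\iso k[G/N']$ has a quotient isomorphic to $G/N$.
\begin{proof}
Otherwise there are open normal subgroups $N_i\to1$ and isomorphisms $kH_i\iso k[G/N_i]$ such that no $H_i$ maps onto $G/N$. Put $S_n=k[[G]]/\Jac^n(k[[G]])$. For fixed $n$ and large $i$, these isomorphisms identify $kH_i/\Jac^n(kH_i)$ with the finite ring $S_n$. After passing to a subsequence, the image of $H_i$ in $S_n^\times$ is a group $H(n)$ which is independent of $i\geq n$.

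For $m\geq n$, the surjections $kH_m\to kH(m)\to S_n$ show that $kH(m)/\Jac^n(kH(m))\iso S_n$. So $H=\varprojlim H(n)$ satisfies $k[[H]]\iso k[[G]]$, and hence $H\iso G$. But then $G/N$ is a quotient of some $H(n)$, and therefore of $H_n$. This is a contradiction.
\end{proof}
\end{corollary}

\begin{remark}
We do not know whether Theorem \ref{thm_main} holds over $k$ when $\fg$ has an ideal of dimension three and $G$ is not pro-$p$. The basic example is $\PGL_2(\Z_p)$, for which we obtain rigidity only over $\OO$. Theorem \ref{thm_prop_iso} does not cover the Heisenberg group over $\Z_p$. Finally, all conjugacy classes of a finite group have dimension zero, so our arguments do not decide the modular isomorphism problem for finite $p$-groups.
\end{remark}

\end{document}
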